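# Blow-up of the vorticity at the impact of a rigid body in a 3D perfect fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rigid body moves freely in a bounded three-dimensional container filled with an incompressible perfect fluid. We determine what happens to the vorticity when the body strikes the wall. For an open set of initial data, with no symmetry, no forcing and no smallness of the vorticity, the solution is classical up to the impact time $T$, and its vorticity becomes infinite at that time. The rate is $(T-t)^{-a}$ with $a=\lambda_1/(\lambda_1+\lambda_2)$, where $\lambda_1\ge\lambda_2>0$ are the relative principal curvatures at the point of impact. The velocity and the vorticity follow explicit self-similar profiles, and the Beale–Kato–Majda integral stays finite. For a small strongly convex body, we also show that from every starting position there is a throw which, if fast enough, makes a generic initial vorticity blow up.

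## 1. Introduction

This paper is about the **vorticity of a perfect fluid squeezed between a rigid body and a wall**. The fluid obeys the 3D incompressible Euler equations, and the body is driven by the fluid pressure alone. The system is recalled in Section 2. Its classical solutions exist for short times [12, 9], with estimates that degenerate as the distance $h$ between the body and the wall tends to zero.

Unlike a viscous fluid [10], a perfect fluid does not prevent **collisions**. Houot and Munnier [11] showed that a disc in a planar potential flow can reach a wall with nonzero speed. Munnier and Ramdani [16] treated more general symmetric planar shapes. Coutand [5] allowed a small vorticity, again in the plane.

Vortex stretching is absent from all these examples. In three dimensions, the fluid expelled from the gap undergoes a strain of size $1/h$, which is not integrable in time. The question is then whether the vorticity present in the gap remains bounded, and if not, how it blows up. To our knowledge the literature contains no answer, even for a ball approaching a plane.

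We answer this question for nondegenerate contacts. Let $z$ be the point of impact and $\lambda_1\geq\lambda_2>0$ the relative principal curvatures there. Theorem 3.1 shows that, for an open set of data, the **vorticity blows up** near $(T,z)$ according to

$$
|\omega(t,x)|\asymp \big(T-t+|x-z|^2\big)^{-a},\qquad a=\frac{\lambda_1}{\lambda_1+\lambda_2}\in\Big[\frac12,1\Big). \tag{1.1}
$$

It also gives the profiles of the velocity and of the vorticity in closed form. The body has six degrees of freedom and any inertia. The initial vorticity may be large, provided that the initial gap is small enough.

We then remove the assumption of a small initial gap. By Theorem 3.3, a small strongly convex body can be thrown **from any position** so as to produce a blow-up. The only condition on the initial vorticity is that its value at one point of the wall avoids one line.

These results may be compared with the **singularities of the Euler equations in a fixed domain**. We refer to Elgindi [6] for $C^{1,\alpha}$ data and to Chen and Hou [4] for smooth axisymmetric data in a cylinder. Smooth data without boundary are treated in a recent preprint of OpenAI and in [1, 17]. Our singularity is of a different kind, since it is caused by the closing of the gap, and it says nothing about fixed domains. On the other hand, it persists under all small perturbations of the data. For a collapsing free boundary, Luo and Yang [14] recently obtained a blow-up of the gradient of the vorticity.

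The proof rests on a **div-curl estimate which is uniform in the width of the gap** (Proposition 4.2). It shows that the velocity induced by the vorticity is less singular than an explicit squeezing field, by a fixed power of $h$, even though the vorticity is unbounded. We borrow two devices from the insulated conductivity problem: the repeated reflection of a thin gap [2], and the Harnack argument of Li and Yang [13]. The squeezing field turns out to have explicit Lagrangian invariants, and these give the profile of the vorticity.

## 2. A rigid body in a container filled with a perfect fluid

### 2.1. The equations

Let $\Omega\subset\mathbb R^3$ be a smooth bounded connected open set. The body is the closure of a smooth bounded domain with connected boundary. Its position is $q\in SE(3)$, and it then occupies a set $\mathcal S(q)$. The position is *admissible* if $\mathcal S(q)\subset\Omega$. In that case the fluid fills $\mathcal F=\Omega\setminus\mathcal S$, and $n$ is the unit normal pointing out of $\mathcal F$.

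Let $\zeta_1,\dots,\zeta_6$ be the unit translations and the unit rotations about the center of mass, along axes attached to the body. The solid velocity is $u_{\mathcal S}=\sum_i p_i\zeta_i$, with $p=(\ell,\varpi)\in\mathbb R^6$. The system reads

$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla\pi=0,\quad \operatorname{div}u=0 &&\text{in }\mathcal F(t),\\
&u\cdot n=0\ \text{ on }\partial\Omega,\qquad u\cdot n=u_{\mathcal S}\cdot n&&\text{on }\partial\mathcal S(t),\\
&\mathcal M_g\,p'+\Gamma(p)=\Big(\int_{\partial\mathcal S(t)}\pi\,\zeta_i\cdot n\Big)_{1\le i\le6}.
\end{aligned}\tag{2.1}
$$

Here $\mathcal M_g=\operatorname{diag}(m\,\mathrm{Id},\mathcal J)$ is constant and positive definite, and $\Gamma(p)=(m\,\varpi\wedge\ell,\ \varpi\wedge\mathcal J\varpi)$. A pair $(p,u)$ is *compatible* if $u$ is divergence-free and satisfies the two boundary conditions.

### 2.2. Energy and Cauchy theory

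Fix $\alpha\in(0,1)$, and write $[\,\cdot\,]_\alpha$ for the Hölder seminorm.

**Proposition 2.1** ([9, Theorem 4]). *For an admissible position and compatible data $(p_0,u_0)\in\mathbb R^6\times C^{1,\alpha}$, system (2.1) has a unique local solution with $p$ continuous and $u\in L^\infty_tC^{1,\alpha}$. Moreover $p\in C^1$, $u\in C_tC^{1,\alpha'}$ and $\partial_tu\in C_tC^{\alpha'}$ for all $\alpha'<\alpha$.*

The energy $\mathcal M_gp\cdot p+\|u\|_{L^2}^2$ is conserved. The solution continues as long as the body stays at a distance from the wall bounded below and $\|u\|_{C^{1,\alpha}}$ stays bounded. Indeed, $p'$ is then bounded by (2.3) below, and $\nabla\pi$ is bounded by its Neumann problem. So the state has a limit, from which one restarts.

Let $X$ be the flow of $u$. The vorticity $\omega=\operatorname{curl}u$ satisfies $\frac{d}{dt}\omega(t,X)=(\nabla u\,\omega)(t,X)$, where $(\nabla u)_{ij}=\partial_ju_i$. Comparing two trajectories gives

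$$
[\omega(t)]_\alpha\le[\omega_0]_\alpha+\int_0^t\Big(2\operatorname{Lip}(u)\,[\omega]_\alpha+[\nabla u]_\alpha\|\omega\|_\infty\Big). \tag{2.2}
$$

### 2.3. Elimination of the pressure from Newton's equations

The Kirchhoff potential $\Phi_i$ is harmonic in $\mathcal F$, with $\partial_n\Phi_i=\zeta_i\cdot n$ on $\partial\mathcal S$ and $\partial_n\Phi_i=0$ on $\partial\Omega$. The added inertia $\mathcal M_a=(\int_{\mathcal F}\nabla\Phi_i\cdot\nabla\Phi_j)_{i,j}$ is positive semidefinite. The next identity adapts to our setting the computations of [7] in the plane and of [8, Proposition 2.2] in the whole space.

**Lemma 2.2.** *For $1\le i\le 6$,*

$$
\big((\mathcal M_g+\mathcal M_a)p'+\Gamma(p)\big)_i=-\int_{\partial\mathcal S}\Big(\frac{|u|^2}{2}\,\zeta_i\cdot n+\big((u_{\mathcal S}-u)\cdot\nabla\Phi_i\big)\,u_{\mathcal S}\cdot n\Big)-\int_{\mathcal F}(\omega\wedge u)\cdot\nabla\Phi_i. \tag{2.3}
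$$

*Proof.* We have $\int_{\partial\mathcal S}\pi\,\zeta_i\cdot n=\int_{\mathcal F}\nabla\pi\cdot\nabla\Phi_i$ and $-\nabla\pi=\partial_tu+\nabla|u|^2/2+\omega\wedge u$. Only the contribution of $\partial_tu$ needs a computation.

Fix a time $t_0$, and let $\varphi$ be a smooth time-independent extension of $\Phi_i(t_0)$. Differentiate at $t_0$ the identity

$$
\int_{\mathcal F(t)}u\cdot\nabla\varphi=\sum_jp_j\int_{\partial\mathcal S(t)}\varphi\,\zeta_j\cdot n .
$$

Since $\zeta_j\cdot n$ and the surface measure are carried by the body, this gives

$$
\int_{\mathcal F}\partial_tu\cdot\nabla\Phi_i+\int_{\partial\mathcal S}(u\cdot\nabla\Phi_i)\,u_{\mathcal S}\cdot n=(\mathcal M_ap')_i+\int_{\partial\mathcal S}(u_{\mathcal S}\cdot\nabla\Phi_i)\,u_{\mathcal S}\cdot n .\qquad\square
$$

### 2.4. Geometry near a contact

Choose a smooth function $d_1$ on $\mathbb R^3$ which is positive in $\Omega$ and equals the signed distance to $\partial\Omega$ near $\partial\Omega$. Choose likewise $d_2$, attached to the body, positive outside $\mathcal S$ and equal to the signed distance near $\partial\mathcal S$. Set

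$$
H=d_1+d_2,\qquad \theta=d_1/H .
$$

For admissible positions, $\theta=0$ on $\partial\Omega$ and $\theta=1$ on $\partial\mathcal S$.

**Definition 2.3.** A *contact position* is a position $q_*$ such that $\mathcal S(q_*)\subset\overline\Omega$ meets $\partial\Omega$. It is *regular* if the intersection is a single point $z_*$ and $\nabla^2H(z_*)$ is positive definite on the tangent plane.

Fix a regular contact position $q_*$. Until the end of Section 6, and in the Appendix, positions are taken in a small neighborhood of $q_*$. Constants are uniform over the admissible positions of this neighborhood.

By the implicit function theorem, $d_2|_{\partial\Omega}$ has a unique minimum point $z$, which depends smoothly on $q$. The minimum is $h=\operatorname{dist}(\mathcal S,\partial\Omega)$, and we may assume $h<1/2$. Put

$$
e=\nabla d_1(z)=-\nabla d_2(z),\qquad A=\nabla^2H(z),\qquad \hat A=A/\operatorname{tr}A,\qquad V=-u_{\mathcal S}(z)\cdot e .
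$$

Along a motion, $h'=-V$. We have $Ae=0$. The two other eigenvalues $\lambda_1\ge\lambda_2>0$ of $A$ are the relative principal curvatures. Let $e_1,e_2$ be corresponding orthonormal eigenvectors, and set

$$
a=a_1=\frac{\lambda_1}{\lambda_1+\lambda_2},\qquad a_2=1-a,\qquad y=x-z,\qquad \rho=(h+|y|^2)^{1/2}.
$$

In the frame $(e_1,e_2,e)$, the fluid near $z$ is the gap

$$
f(y')<y_3<f(y')+h+g(y').
$$

The functions $f,g$ are uniformly smooth, they vanish at $0$ together with their gradients, and $g\asymp|y'|^2$. Consequently, throughout $\mathcal F$,

$$
h\le H\asymp\rho^2,\qquad H=h+\tfrac12\,y\cdot Ay+O(\rho^3),\qquad\nabla H=Ay+O(\rho^2), \tag{2.4}
$$

and

$$
\int_{\mathcal F}\rho^{-\gamma}\le C_\gamma\quad(\gamma<4),\qquad\int_{\partial\mathcal S}\rho^{-2}\le C|\log h| . \tag{2.5}
$$

Two nearby points of $\overline{\mathcal F}$ are joined in $\overline{\mathcal F}$ by a path of length comparable to their distance. In the gap, one moves at constant relative height and then vertically. Hence $\operatorname{Lip}(v)\le C\|v\|_{W^{1,\infty}(\mathcal F)}$ for every $v$.

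## 3. The blow-up of the vorticity

### 3.1. The profiles

Suppose that the body reaches a regular contact position at time $T$ with normal speed $V>0$. In this section and in Section 6, the letters $z,e,e_i,A,\lambda_i,a_i,V$ denote the values *at time $T$*, and $y=x-z$. Let $P$ be the orthogonal projection on $e^\perp$. Define

$$
\tau=T-t,\qquad R=(\tau+|y|^2)^{1/2},
$$

$$
\bar H=V\tau+\sum_{i=1}^2\frac{\lambda_iy_i^2}{2},\qquad G=V\tau+\sum_{i=1}^2\frac{\lambda_iy_i^2}{2+4a_i}.
$$

The velocity profile, and the vorticity profile generated by a vector $\xi\in\mathbb R^3$, are

$$
\bar u=\frac{V\hat Ay}{\bar H},\qquad
\bar\omega[\xi]=\Big(P-\frac{\hat Ay\otimes\nabla G}{\bar H}\Big)\sum_{i=1}^2\Big(\frac{VT}{G}\Big)^{a_i}(\xi\cdot e_i)\,e_i . \tag{3.1}
$$

Here $(b\otimes b')\xi=(b'\cdot\xi)\,b$.

### 3.2. Case of a body starting near the wall

**Theorem 3.1.** *Let $q_*$ be a regular contact position, with contact point $z_*$, and let $M\ge1$. There are $\varepsilon_0,r,\delta,\kappa,C>0$ with the following property. Let $\varepsilon\le\varepsilon_0$, let $q_0$ be an admissible position within distance $\varepsilon$ of $q_*$, and let $(p_0,u_0)$ be compatible $C^{1,\alpha}$ data such that*

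$$
|p_0|+\|u_0\|_{L^2}+\|\omega_0\|_{C^\alpha}\le M,\qquad h'(0)\le-1/M .
$$

*(i) The lifespan $T$ of the classical solution is at most $2Mh(0)$. As $t\to T$, the velocity $p(t)$ converges, and the body reaches a regular contact position with normal speed $V\geq 1/(2M)$.*

*(ii) For $t<T$ and $x\in\overline{\mathcal F(t)}$ with $|y|\le r$, one has $|u-\bar u|\le CR^{\delta-1}$.*

*(iii) One has $|\omega|\le C(1+T/R^2)^a$ throughout the fluid. Where $R^2\le T$,*

$$
\big|\omega-\bar\omega[\omega_0(z_*)]\big|\le C\Big(\varepsilon^\kappa+\frac{R^2}{T}\Big)\Big(\frac{T}{R^2}\Big)^a . \tag{3.2}
$$

*(iv) If $|\omega_0(z_*)\wedge n(z_*)|\ge1/M$, then the vorticity blows up:*

$$
|\omega|\ge C^{-1}(T/R^2)^{1-a}\qquad\text{where }R^2\le T .
$$

*If $\lambda_1>\lambda_2$ at $q_*$ and $|\omega_0(z_*)\cdot e_1(q_*)|\ge1/M$, then*

$$
C^{-1}(T/R^2)^a\le|\omega|\le C(T/R^2)^a\qquad\text{where }R^2\le T/C .
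$$

**Remark 3.2.**

**1)** The hypotheses can be met uniformly as $\varepsilon\to0$. Take any smooth field $b$ on $\mathbb R^3$, and any $p_0$ for which the body moves towards the wall. Set $u_0=\sum_ip_{0,i}\nabla\Phi_i+\mathbb Pb$, where $\mathbb P$ is the Leray projector of $\mathcal F(q_0)$. Then $u_0$ is smooth, $\omega_0=\operatorname{curl}b$, and $\|u_0\|_{L^2}$ is bounded by Proposition 4.5. With strict inequalities, the hypotheses define an open set of data.

**2)** For a ball striking a flat or spherical part of the wall, $a=1-a=1/2$. The first condition in (iv) then already gives $\|\omega(t)\|_\infty\asymp(T-t)^{-1/2}$. Ellipsoids provide contacts with every value $a\in(1/2,1)$.

**3)** Since $a<1$, the integral $\int_0^T\|\omega\|_\infty\,dt$ is finite. In a fixed smooth domain, this would keep the vorticity bounded, by the criterion of [3] and its versions with boundary.

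### 3.3. Case of a body starting anywhere

We now assume that **every contact position is regular**. This holds if the body is convex, with principal curvatures at least $1/r_0$, and $\Omega$ satisfies an interior ball condition with a radius larger than $r_0$. Indeed, by Blaschke's rolling theorem, the body then lies in the ball of radius $r_0$ tangent at a contact point. In particular, the assumption holds for every sufficiently small copy of a convex body with positive curvatures.

**Theorem 3.3.** *Let $q_0$ be any admissible position. There are $p^\circ\in\mathbb R^6$, a point $x^\circ\in\partial\Omega$ and a subspace $L\subset\mathbb R^3$ of dimension at most one with the following property. Put $u^\circ=\sum_ip_i^\circ\nabla\Phi_i$. For every $\gamma>0$ there is a neighborhood of $(p^\circ,u^\circ)$, among compatible data in $\mathbb R^6\times C^{1,\alpha}$, in which the condition*

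$$
\operatorname{dist}(\omega_0(x^\circ),L)>\gamma\|\omega_0\|_{C^\alpha} \tag{3.3}
$$

*implies blow-up. More precisely, the solution is classical up to an impact time $T$, and*

$$
c\,(T-t)^{-(1-a)}\le\|\omega(t)\|_\infty\le C\,(T-t)^{-a}\qquad\text{as }t\to T, \tag{3.4}
$$

*where $a$ is the exponent of that impact and $c,C>0$ depend on the solution.*

System (2.1) is invariant under $(p,u)(t)\mapsto\Lambda(p,u)(\Lambda t)$. This gives a statement for a prescribed vorticity of any size.

**Corollary 3.4.** *Let $w\in C^{1,\alpha}$ be divergence-free and tangent to $\partial\mathcal F(q_0)$, with $\operatorname{curl}w(x^\circ)\notin L$. For all large $\Lambda$, the solution with data $(\Lambda p^\circ,\Lambda u^\circ+w)$ satisfies (3.4).*

### 3.4. Plan of the proofs

Section 4 describes the velocity at a fixed time. Section 5 shows that this description persists up to the impact. Section 6 computes the stretching and completes the proof of Theorem 3.1. Theorem 3.3 is proved in Section 7. Two elliptic estimates are postponed to the Appendix.

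## 4. Asymptotics of the velocity in the gap

In this section the position is fixed, and the notation is that of Section 2.4.

### 4.1. An explicit squeezing field

**Lemma 4.1.** *There is a smooth field $U$ on $\overline{\mathcal F}$, linear in $p$ and smooth in $q$, which satisfies the boundary conditions of (2.1) and*

$$
U=\frac{V\hat Ay}{H}+O(|p|), \tag{4.1}
$$

$$
\nabla U=\frac VH\Big[\hat A-\frac{\hat Ay\otimes Ay}{H}+\Big(\frac{\hat Ay\cdot Ay}{H}-1\Big)e\otimes e\Big]+O\Big(\frac{|p|}\rho\Big). \tag{4.2}
$$

*Moreover $|U|+|\operatorname{div}U|+|\operatorname{curl}U|\le C|p|/\rho$ and $\|U\|_{C^2}\le C|p|h^{-2}$. If $V\ge0$, then for every unit vector $\xi$,*

$$
\xi\cdot\nabla U\,\xi\le aV/H+C|p|/\rho . \tag{4.3}
$$

*Proof.* In a fixed small neighborhood of $z_*$, the fields $n_i=\nabla d_i$ have unit length and $\Delta H\ge c>0$. There we set

$$
\nu=\frac{n_1-n_2}2,\qquad W=u_{\mathcal S}\cdot n_2,\qquad \mu=\frac{W}{\Delta H},
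$$

$$
b=\Big(\theta-\frac12\Big)\mu\frac{|\nabla H|^2}{H}-\theta W,\qquad U_{\rm in}=\mu\frac{\nabla H}{H}+b\,\frac{\nu}{|\nu|^2}.
$$

We have $\nabla H\cdot n_1=\nabla H\cdot n_2=|\nabla H|^2/2$ and $\nu\cdot n_1=-\nu\cdot n_2=|\nu|^2$. Hence $U_{\rm in}\cdot n_1=0$ where $\theta=0$, and $U_{\rm in}\cdot n_2=W$ where $\theta=1$.

Let $\chi$ be a fixed cutoff, supported in this neighborhood and equal to $1$ near $z_*$. The field

$$
U=\chi U_{\rm in}+(1-\chi)\,\theta u_{\mathcal S}
$$

satisfies the boundary conditions. Where $\chi\neq1$ we have $\rho\ge c$, and all the estimates are trivial.

Where $\chi=1$, (2.4) gives $b=O(|p|)$ and

$$
\nabla\theta=\frac\nu H+\Big(\frac12-\theta\Big)\frac{\nabla H}H=\frac\nu H+O\Big(\frac1\rho\Big),\qquad\nabla\frac{|\nabla H|^2}H=O\Big(\frac1\rho\Big).
$$

Therefore

$$
\nabla U=\frac \mu H\Big[\nabla^2H-\frac{\nabla H\otimes\nabla H}H+\Big(\frac{|\nabla H|^2}H-\Delta H\Big)\frac{\nu\otimes\nu}{|\nu|^2}\Big]+O\Big(\frac{|p|}\rho\Big).
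$$

Now $\mu=V/\operatorname{tr}A+O(|p|\rho)$, $\nabla^2H=A+O(\rho)$ and $\nu=e+O(\rho)$. This proves (4.1) and (4.2). One more differentiation gives $|\nabla^2U|\le C|p|\rho^{-3}$.

The bracket in (4.2) is symmetric and trace-free, which gives the bounds on the divergence and the curl. Its second term is negative semidefinite. Finally, (2.4) yields

$$
\hat Ay\cdot Ay\le a\,y\cdot Ay\le(2a+C\rho)H .
$$

Since $\hat Ae=0$ and $2a-1\le a$, we obtain (4.3). $\square$

### 4.2. A uniform div-curl estimate

For $v\in C^1(\overline{\mathcal F})$ and $\delta\in(0,1)$, let

$$
N(v)=\|v\|_{L^2}+\sup_{\mathcal F}\rho^{2-\delta}\big(|\operatorname{div}v|+|\operatorname{curl}v|\big).
$$

**Proposition 4.2.** *There is $\delta_0\in(0,1)$ such that, for $0<\delta\le\delta_0$ and $6\le\beta<\infty$, every $v\in C^1(\overline{\mathcal F})$ tangent to $\partial\mathcal F$ satisfies*

$$
|v|\le C_\delta\,N(v)\,\rho^{\delta-1},\qquad\|\nabla v\|_{L^\beta(\mathcal F)}\le C_{\delta,\beta}\,N(v)\,h^{\delta/2-1}.
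$$

The exponent $\delta_0$ comes from the following Liouville lemma. Its proof is the Harnack argument of [13].

**Lemma 4.3.** *Let $Q$ be a quadratic form on $\mathbb R^2$ with $c_1|Y|^2\le Q(Y)\le c_2|Y|^2$, where $c_1>0$. Let $b\ge0$ and $\mathcal O=\{Y:b+|Y|^2>0\}$. There is $\delta_0\in(0,1)$, depending only on $c_1,c_2$, such that for $0<\delta\le\delta_0$, every weak solution $\varphi\in C^1(\mathcal O)$ of*

$$
\operatorname{div}\big((b+Q)\nabla\varphi\big)=0,\qquad|\nabla\varphi|\le(b+|Y|^2)^{(\delta-1)/2},
$$

*is constant.*

*Proof.* By the gradient bound, $\varphi$ is continuous on $\mathbb R^2$ and $\operatorname{osc}_{B_s}\varphi\le C_\delta s^\delta$.

The maximum principle holds on each disc $B_s$. For $b>0$ this is standard. For $b=0$, test the equation with $(\varphi-\max_{\partial B_s}\varphi)_+\mathbf 1_{B_s}$, cut off at distance $\iota$ from the origin. The error due to the cutoff is $O(\iota^{2+\delta})$.

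On $\{s/2<|Y|<2s\}$, the coefficient $b+Q$ is comparable to the constant $b+s^2$. Harnack's inequality therefore holds on $\partial B_s$, with a constant $C_H$ depending only on $c_1,c_2$. Apply it to $\varphi-\inf_{B_{2s}}\varphi$ and to $\sup_{B_{2s}}\varphi-\varphi$, and add. With the maximum principle, this gives

$$
\operatorname{osc}_{B_s}\varphi\le\frac{C_H-1}{C_H+1}\operatorname{osc}_{B_{2s}}\varphi .
$$

Choose $\delta_0$ with $2^{\delta_0}(C_H-1)<C_H+1$, and iterate towards infinity. $\square$

*Proof of Proposition 4.2.* We use the local estimate of Lemma 8.1. Suppose that the first inequality fails. Then there are positions $q_k$, tangent fields $v_k$ and points $x_k$ such that

$$
\sup\rho^{1-\delta}|v_k|=s_k^{1-\delta}|v_k(x_k)|=1,\qquad s_k=\rho(x_k),\qquad N_k=N(v_k)\to0 .
$$

The set $\mathcal F\cap B(x_k,s_k/2)$ has volume comparable to $s_k^4$. Lemma 8.1 thus gives $1\le CN_k(1+s_k^{-1-\delta})$, so $s_k\to0$.

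Use the gap coordinates of $q_k$, and let $y_k$ denote the coordinates of $x_k$. After extraction,

$$
\frac{h_k}{s_k^2}\to b,\qquad\frac{y_k'}{s_k}\to Y_\infty,\qquad\frac{g_k(s_kY)}{s_k^2}\to Q(Y),\qquad b+|Y_\infty|^2=1 .
$$

The form $Q$ is as in Lemma 4.3, with $c_1,c_2$ depending only on the neighborhood of $q_*$. For $\vartheta\in[0,1]$, define

$$
w_k(Y,\vartheta)=s_k^{1-\delta}\,v_k\big(s_kY,\ f_k(s_kY)+\vartheta(h_k+g_k(s_kY))\big).
$$

By the Hölder bound in Lemma 8.1, the $w_k$ are equicontinuous on compact subsets of $\mathcal O\times[0,1]$. On such sets their oscillation in $\vartheta$ is $O(s_k^{1/2})$. A subsequence thus converges locally uniformly to a field $w(Y)$ with

$$
|w|\le(b+|Y|^2)^{(\delta-1)/2},\qquad|w(Y_\infty)|=1 .
$$

Tangency at $\vartheta=0$ gives $w_3=0$.

For $\psi\in C_c^\infty(\mathcal O)$, integrate $v_k\cdot\nabla[\psi(y'/s_k)]$ by parts over the gap. There is no boundary term, and the term containing $\operatorname{div}v_k$ is $O(N_ks_k^{2+\delta})$. Dividing by $s_k^{2+\delta}$ and passing to the limit gives

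$$
\int(b+Q)\,w\cdot\nabla\psi=0 .
$$

Next, dilate a smooth Jordan curve of $\mathcal O$ by $s_k$ and lift it to the wall. By Stokes' theorem on the wall, the circulation of $v_k$ along the lifted curve is bounded by

$$
CN_k\int_{|y'|\le Cs_k}|y'|^{\delta-2}\,dy'\le CN_ks_k^\delta .
$$

Dividing by $s_k^\delta$, we find that $w$ has zero circulation along every such curve, including those which surround the origin.

Hence $w=\nabla\varphi$, with $\varphi$ as in Lemma 4.3. Thus $w=0$, a contradiction.

For the second inequality, insert the first one in Lemma 8.1. The $L^\beta$ mean of $\nabla v$ on each set $D$ of that lemma is at most $CN(v)s^{\delta-2}\le CN(v)h^{\delta/2-1}$. It remains to sum over a cover of $\mathcal F$ by such sets with bounded overlap. $\square$

### 4.3. Estimates on the remainder and on the acceleration

Shrinking the neighborhood of $q_*$, we fix $\bar a<1$ such that $a\le\bar a$ in it. From now on,

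$$
\delta=\min(\delta_0,\,2-2\bar a),\qquad\sigma=\delta/4 .
$$

**Proposition 4.4.** *Let $(p,u)$ be compatible, with $u\in C^{1,\alpha}$ and*

$$
|p|+\|u\|_{L^2}+\sup\rho^{2-\delta}|\omega|\le K. \tag{4.4}
$$

*Then $v=u-U$ satisfies*

$$
|v|\le CK\rho^{\delta-1},\qquad[\nabla u]_\alpha+[\nabla v]_\alpha\le C\big([\omega]_\alpha+h^{-2}(K+\|v\|_{W^{1,\infty}})\big). \tag{4.5}
$$

*If in addition $[\omega]_\alpha\le Kh^{-l}$ for some $l\ge3$, then*

$$
\|\nabla v\|_\infty\le C_l\,K\,h^{\sigma-1}. \tag{4.6}
$$

The exponent in (4.6) does not depend on $l$. A crude polynomial bound on $[\omega]_\alpha$ will therefore be enough.

*Proof.* The field $v$ is tangent to $\partial\mathcal F$, and $N(v)\le CK$ by Lemma 4.1 and (2.5). So (4.5) follows from Proposition 4.2 and Lemma 8.2.

For $s\le ch$ and $x\in\overline{\mathcal F}$, the set $\mathcal F\cap B(x,s)$ has volume comparable to $s^3$. Averaging over it gives

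$$
|\nabla v(x)|\le Cs^{-3/\beta}\|\nabla v\|_{L^\beta}+s^\alpha[\nabla v]_\alpha .
$$

Take $s^\alpha=c'h^l$, with $c'$ small. By (4.5), the last term is at most $CK+\frac12\|\nabla v\|_\infty$. Take $\beta=12l/(\alpha\delta)$. By Proposition 4.2, the first term is at most $C_lKh^{-\delta/4}h^{\delta/2-1}$. $\square$

**Proposition 4.5.** *One has $\|\nabla\Phi_i\|_{L^2}\le C$ and $|\nabla\Phi_i|\le C/\rho$. At any time at which a solution satisfies (4.4),*

$$
|p'|+|V'|\le CK^2|\log h| . \tag{4.7}
$$

*Proof.* Write $\zeta_i=\operatorname{curl}\Xi_i$, where $\Xi_i$ is a polynomial with bounded coefficients vanishing at $z$. The field $\operatorname{curl}(\theta\Xi_i)$ is divergence-free and is $O(1/\rho)$. It has the same normal trace as $\nabla\Phi_i$, because $\nabla\theta$ is normal to $\partial\mathcal F$. Kelvin's minimum energy principle and (2.5) give the $L^2$ bound.

The pointwise bound follows from Proposition 4.4, applied to $\nabla\Phi_i$. Likewise $|u|\le CK/\rho$. The right-hand side of (2.3) is therefore bounded by

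$$
CK^2\Big(\int_{\partial\mathcal S}\rho^{-2}+\int_{\mathcal F}\rho^{\delta-4}\Big)\le CK^2|\log h| .
$$

We conclude with $\mathcal M_g+\mathcal M_a\ge\mathcal M_g$ and $|V'|\le C(|p'|+|p|^2)$. $\square$

## 5. Estimates up to the impact: Proof of Theorem 3.1 (i)

Constants may now depend on $M$, but not on $\varepsilon$. Write $h_0=h(0)\le C\varepsilon$. By conservation of energy, $|p|+\|u\|_{L^2}\le C$. In particular, the position remains $O(\varepsilon)$-close to $q_*$ for $t\le2Mh_0$.

Let $K_0=4M(1+\operatorname{diam}\Omega)^2$ and $v=u-U$. Consider the conditions

$$
V\ge\frac1{2M},\qquad\sup\rho^{2-\delta}|\omega|\le K_0,\qquad\|\nabla v\|_\infty\le\frac1h . \tag{5.1}
$$

The three quantities are continuous in time. For small $\varepsilon$, the inequalities are strict at $t=0$, the last one by (4.6). We assume (5.1) on an interval $[0,t_1]$ and show that the inequalities are strict there. On this interval $h$ decreases and $dt\le2M|dh|$.

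**Step 1: the speed.** By (4.7), $|V(t)-V(0)|\le Ch_0|\log h_0|$. So the first inequality is strict.

**Step 2: the remainder.** By Lemma 4.1, (4.5) and (5.1),

$$
|u|\le C/\rho,\qquad\operatorname{Lip}(u)+\|\omega\|_\infty\le C/h,\qquad[\nabla u]_\alpha\le C\big([\omega]_\alpha+h^{-3}\big).
$$

Hence (2.2) becomes

$$
[\omega(t)]_\alpha\le M+C\int_0^th^{-1}\big([\omega]_\alpha+h^{-3}\big).
$$

Since $\int_0^th^{-1}\le2M\log(h_0/h(t))$, Gronwall's lemma gives $[\omega]_\alpha\le Ch^{-l}$, with $C$ and $l\ge3$ independent of $\varepsilon$. By (4.6),

$$
\|\nabla v\|_\infty\le Ch^{\sigma-1}. \tag{5.2}
$$

So the third inequality is strict.

**Step 3: the vorticity.** Fix a trajectory, and write $H(t)$ and $\omega(t)$ for the values along it. By (4.3) and (5.2),

$$
|\omega(t)|\le M\exp\Big(Ch_0^\sigma+\bar a\int_0^t\frac VH\Big).
$$

We have $|H'|\le|\partial_td_2|+|u||\nabla H|\le C$. For $t'\le t$, it follows that

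$$
H(t)\le H(t')+C(t-t')\le H(t')+Ch(t')\le C_1H(t').
$$

Thus $H(t')\ge\max(h(t'),H(t)/C_1)$, and

$$
\int_0^t\frac VH\le\int_0^{h_0}\frac{dh}{\max(h,H(t)/C_1)}\le\log\Big(1+\frac{3C_1h_0}{H(t)}\Big).
$$

For small $\varepsilon$, we obtain throughout the fluid

$$
|\omega|\le2M\big(1+Ch_0/\rho^2\big)^{\bar a}. \tag{5.3}
$$

Since $2\bar a\le2-\delta$, this gives $\rho^{2-\delta}|\omega|\le K_0/2+Ch_0^{\bar a}$. So the second inequality is strict.

**Conclusion.** Conditions (5.1), and all the bounds above, hold on the whole lifespan $[0,T)$, and $T\le2Mh_0$. They control $\|u\|_{C^{1,\alpha}}$ by a power of $1/h$. By the continuation criterion, $h\to0$ as $t\to T$. By (4.7), $p$ and $V$ converge. The limit position is $O(\varepsilon)$-close to $q_*$, so it is a regular contact position. $\square$

## 6. Stretching in the gap: Proof of Theorem 3.1 (ii)–(iv)

### 6.1. Freezing the geometry

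We return to the notation of Section 3.1. Between times $t$ and $T$, the quantities $z,e,A$ change by $O(\tau)$. By (4.7), the normal speed changes by $O(\tau|\log\tau|)$. Hence $\rho\asymp R$ and $H=\bar H+O(R^3)$.

Fix $r$ so small that $\bar H\asymp G\asymp R^2$ in the part of the fluid where $|y|\le r$. In this region, (4.1), (4.2), (4.5) and (5.2) give

$$
u=\bar u+O(R^{\delta-1}),\qquad\nabla u=\nabla\bar u+\frac{\bar D\bar H}{\bar H}\,e\otimes e+O(\tau^{\sigma-1}), \tag{6.1}
$$

where $\bar D=\partial_t+\bar u\cdot\nabla$. This proves (ii).

Since $|u|\le C\tau^{-1/2}$, each particle moves by at most $C\sqrt T$. A trajectory which visits $B(z,r/2)$ therefore remains in $B(z,r)$. We call it a *gap trajectory*. Because $y\cdot\bar u\ge0$, it satisfies $|y|'\ge-C\tau^{(\delta-1)/2}$. Thus

$$
|y(t')|\le|y(t)|+C(T-t')^{(1+\delta)/2}\qquad\text{for }t'\le t. \tag{6.2}
$$

### 6.2. Lagrangian invariants

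The definition of $G$ is made so that $G+\hat Ay\cdot\nabla G=\bar H$. It follows that

$$
\bar DG=-\frac{V}{\bar H}\,G,\qquad\bar D\big(y_iG^{a_i}\big)=0\quad(i=1,2). \tag{6.3}
$$

We use the gradients of these two invariants to diagonalize the stretching. Set

$$
\mathcal K=P+\frac{\hat Ay\otimes\nabla G}{G}+\frac G{\bar H}\,e\otimes e,\qquad B=\hat A-e\otimes e=\operatorname{diag}(a,\,1-a,\,-1).
$$

Then

$$
\mathcal K^{-1}=P-\frac{\hat Ay\otimes\nabla G}{\bar H}+\frac{\bar H}G\,e\otimes e .
$$

Both $\mathcal K$ and $\mathcal K^{-1}$ are bounded and commute with $P$. Moreover $|\nabla\mathcal K|+|\nabla\log G|\le C/R$.

**Lemma 6.1.** *Consider a gap trajectory, a time $t_0<T$, and a solution of $\xi'=\nabla u\,\xi$ along the trajectory. Put $\tau_0=T-t_0$, $Z=\mathcal K\xi$ and $s(t)=\int_{t_0}^tV/\bar H$. The following hold for $t\geq t_0$.*

*(a) One has*

$$
\Big|s(t)-\log\frac{G(t_0)}{G(t)}\Big|\le C\tau_0^\sigma,\qquad|Z(t)-\exp(sB)Z(t_0)|\le C\tau_0^\sigma\exp(as)\,|Z(t_0)| .
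$$

*(b) If $|P\xi(t_0)|\ge\eta|\xi(t_0)|$ and $\tau_0^\sigma\le\eta/C$, then*

$$
|\xi(t)|\ge C^{-1}\eta\,\big(G(t_0)/G(t)\big)^{1-a}|\xi(t_0)| .
$$

*(c) There is a constant $\eta_0>0$ such that, if $\xi$ is unbounded, then $|P\xi|>\eta_0|\xi|$ at times arbitrarily close to $T$.*

*Proof.* Let $k_i=\nabla(y_iG^{a_i})$ for $i=1,2$. Let $k_3=e/\bar H$ and $a_3=-1$. The rows of $\mathcal K$ are the vectors $G^{-a_i}k_i$. Set

$$
\mathcal A=\nabla\bar u+\frac{\bar D\bar H}{\bar H}\,e\otimes e .
$$

Differentiating (6.3) in space gives $\bar Dk_i=-\mathcal A^{T}k_i$ for $i=1,2$. The same identity is immediate for $i=3$. Therefore

$$
\bar D\mathcal K+\mathcal K\mathcal A=\frac V{\bar H}\,B\mathcal K .
$$

The derivative along the trajectory is $\bar D+(u-\bar u)\cdot\nabla$. By (6.1), and since $R^{\delta-2}\le\tau^{\sigma-1}$, we get

$$
(\log G)'=-s'+O(\tau^{\sigma-1}),\qquad Z'=s'BZ+EZ,\qquad|E|\le C\tau^{\sigma-1}. \tag{6.4}
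$$

The function $s$ is increasing and $B\le a\,\mathrm{Id}$. Duhamel's formula and Gronwall's lemma, applied to $\exp(-as)Z$, give (a).

Let $Z_\parallel=|PZ|$ and $Z_\perp=|Z\cdot e|$. By (6.4),

$$
Z_\parallel'\ge(1-a)s'Z_\parallel-|E|(Z_\parallel+Z_\perp),\qquad Z_\perp'\le|E|(Z_\parallel+Z_\perp).
$$

For $\xi\neq0$, the ratio $Z_\parallel/(Z_\parallel+Z_\perp)$ thus has derivative at least $-|E|$. Under the assumptions of (b), it starts above $c\eta$ and stays above $c\eta/2$. Then

$$
(\log Z_\parallel)'\ge(1-a)s'-\frac{2|E|}{c\eta},
$$

which gives (b).

Finally, if $Z_\parallel\le Z_\perp$ for all $t$ near $T$, then $Z_\perp'\le2|E|Z_\perp$ and $\xi$ is bounded. This proves (c). $\square$

### 6.3. End of the proof of Theorem 3.1

Where $|y|\ge r/2$, the upper bound in (iii) follows from (5.3). Otherwise, apply Lemma 6.1 to the trajectory through $(t,x)$, with $t_0=0$ and $\xi=\omega$. By (6.2), its initial point satisfies

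$$
|y(0)|^2\le C(R^2+T^{1+\delta}).
$$

Hence $cT/R^2\le G(0)/G(t)\le C(1+T/R^2)$, and (a) gives the upper bound in (iii).

Suppose now that $R^2\le T$. At the initial point of the trajectory,

$$
|\mathcal K-\mathrm{Id}|+\Big|\frac{G}{VT}-1\Big|\le C\Big(\frac{R^2}T+T^\delta\Big).
$$

This point lies within $C\sqrt\varepsilon$ of $z_*$. The initial vorticity there is therefore $\omega_0(z_*)+O(\varepsilon^{\alpha/2})$. With $\kappa=\min(\sigma,\alpha/2)$, part (a) yields

$$
\omega(t,x)=\mathcal K^{-1}\Big(\frac{VT}G\Big)^B\omega_0(z_*)+O\Big(\Big(\varepsilon^\kappa+\frac{R^2}T\Big)\Big(\frac T{R^2}\Big)^a\Big).
$$

The component of the first term along $e$ is $O(R^2/T)$, and the rest of it is $\bar\omega[\omega_0(z_*)]$. This proves (3.2).

The first assertion of (iv) follows from (b) with $\eta=1/(2M^2)$, since $e=-n(z_*)+O(\varepsilon)$.

For the second assertion, the eigenvalue $\lambda_1$ is simple, so $e_1=\pm e_1(q_*)+O(\varepsilon)$. Thus $|\omega_0(z_*)\cdot e_1|\geq1/(2M)$. Since $\mathcal K$ is bounded, we get $|\bar\omega[\omega_0(z_*)]|\ge c(T/R^2)^a$. This dominates the error in (3.2) when $\varepsilon$ and $R^2/T$ are small. $\square$

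### 6.4. The trapped particle

The next lemma is needed for Theorem 3.3.

**Lemma 6.2.** *Exactly one trajectory on $\partial\Omega$ converges to $z$ as $t\to T$. It satisfies $|y|\le C\tau^{(1+\delta)/2}$.*

*Proof.* Take $t_k\to T$, and consider the wall trajectory which passes through $z$ at time $t_k$. By (6.2), it satisfies the stated bound on $[0,t_k]$. A limit point of the initial positions gives existence. By (6.2) again, every trajectory converging to $z$ satisfies the bound.

Let $d$ be the difference of two such wall trajectories. Where $|y|\le C\tau^{(1+\delta)/2}$, formula (6.1) reads $\nabla u=B/\tau+O(\tau^{\sigma-1})$. Integrating it along a short path on the wall gives

$$
d'=Bd/\tau+O(\tau^{\sigma-1}|d|).
$$

Moreover $|d\cdot e|\le C\sqrt\tau\,|d|$, since both points lie on the wall. Hence $|d|$ is nondecreasing near $T$. As $d\to0$, it vanishes identically. $\square$

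## 7. Throws from an arbitrary position: Proof of Theorem 3.3

**Step 1: a potential flow which ends in an impact.** Let $\mathcal Q$ be the connected component of the set of admissible positions which contains $q_0$. It is relatively compact in $SE(3)$, and its boundary consists of regular contact positions.

We use the following classical fact, proved in [11, 15]. The matrix $\mathcal M_g+\mathcal M_a(q)$ defines a smooth Riemannian metric on $\mathcal Q$. Its geodesics, together with $u=\sum_i p_i\nabla\Phi_i$, solve (2.1).

By Proposition 4.5 and the compactness of $\partial\mathcal Q$, this metric is uniformly equivalent to the one defined by $\mathcal M_g$. Let $T^\circ$ be the infimum of the lengths of the paths from $q_0$ to $\partial\mathcal Q$. It is finite and positive. The closed balls about $q_0$ are compact for radii smaller than $T^\circ$, and not for larger radii.

Some unit-speed geodesic from $q_0$ has lifespan exactly $T^\circ$. Otherwise the exponential map would be defined on a larger closed ball, and the local Hopf–Rinow theorem would make the corresponding metric ball compact. This geodesic converges to some $q_*\in\partial\mathcal Q$.

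From its position at time $t$, a translation of length $h(t)$ reaches the wall. By the definition of $T^\circ$, it follows that

$$
h(t)\ge c\,(T^\circ-t).
$$

Then (4.7) shows that $V=-h'$ has a limit, and this limit is at least $c$. For suitable $M$ and $t_1<T^\circ$, the state at time $t_1$ thus satisfies the hypotheses of Theorem 3.1 with strict inequalities.

Let $p^\circ$ be the initial velocity of this geodesic, and let $X^\circ$ be the flow of the fluid. Let $x^\circ$ be the initial position of the wall particle given by Lemma 6.2. Define

$$
L=\Big\{\xi\in\mathbb R^3:\ \sup_{t<T^\circ}|\nabla X^\circ(t,x^\circ)\xi|<\infty\Big\}.
$$

Take $t_0$ close to $T^\circ$. By Lemma 6.1 (b), $L$ meets the plane $\nabla X^\circ(t_0,x^\circ)^{-1}e^\perp$ only at $0$. Hence $\dim L\le1$.

**Step 2: nearby solutions.** Let $(p_k,u_k)$ be solutions whose data converge to $(p^\circ,u^\circ)$ and satisfy (3.3). It suffices to prove (3.4) along a subsequence.

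Fix $t_2<T^\circ$. Consider the times $t\le t_2$ up to which $h_k$ remains above half the minimum of $h^\circ$ on $[0,t_2]$. For these times, the Schauder estimate recalled in the proof of Lemma 8.2, interpolation and conservation of energy give

$$
\|u_k\|_{C^{1,\alpha}}\le C(1+\|\omega_k\|_{C^\alpha}).
$$

By the vorticity equation and (2.2), for large $k$,

$$
\|\omega_k(t)\|_{C^\alpha}\le C\|\omega_k(0)\|_{C^\alpha}\to0 .
$$

So $u_k$ is bounded in $C^{1,\alpha}$, and $p_k'$ and $\partial_tu_k$ are bounded as in Section 2.2. By Ascoli's theorem and uniqueness, the solutions converge to that of Step 1. In particular, for large $k$ the threshold on $h_k$ is not reached before $t_2$. On $[0,t_2]$, the positions and solid velocities converge uniformly, and $X_k\to X^\circ$ uniformly in $C^1$.

For large $k$, Theorem 3.1 therefore applies from time $t_1$, with uniform constants. This gives an impact time $T_k$ and the upper bound in (3.4).

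The time $T_k$ differs from $t_2$ by $O(h_k(t_2))$. The point and the normal at impact differ by the same order from their values at $t_2$. Since $t_2$ is arbitrary, all three converge to those of the potential flow.

**Step 3: blow-up.** Let $x_k$ be the initial position of the trapped wall particle of the $k$-th solution. The uniform bound and the uniqueness in Lemma 6.2 give $x_k\to x^\circ$. By (3.3), after extraction,

$$
\frac{\omega_k(0,x_k)}{\|\omega_k(0)\|_{C^\alpha}}\to\xi\notin L .
$$

By Lemma 6.1 (c), there is a time $t_2$, as close to $T^\circ$ as we wish, at which

$$
|P\,\nabla X^\circ(t_2,x^\circ)\xi|>\eta_0\,|\nabla X^\circ(t_2,x^\circ)\xi| .
$$

By Step 2, for large $k$ the same inequality holds, with the projection of the $k$-th impact, for the nonzero vector

$$
\omega_k\big(t_2,X_k(t_2,x_k)\big)=\nabla X_k(t_2,x_k)\,\omega_k(0,x_k).
$$

Lemma 6.1 (b) applies from time $t_2$. Along the trapped trajectory, $G\asymp T_k-t$. This gives the lower bound in (3.4). $\square$

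## 8. Appendix. Elliptic estimates in a thin gap

The notation is that of Section 2.4. We write $\langle\,\cdot\,\rangle_D$ for the mean value on $D$.

**Lemma 8.1.** *For $6\le\beta<\infty$ there are $\eta\in(0,1/100)$ and $C$ with the following property. Let $v\in C^1(\overline{\mathcal F})$ be tangent to $\partial\mathcal F$. Let $x_0\in\overline{\mathcal F}$, $s=\rho(x_0)$, $D=\mathcal F\cap B(x_0,\eta s)$ and $D^*=\mathcal F\cap B(x_0,s/2)$. Then*

$$
\frac{\|v\|_{L^\infty(D)}}s+\frac{[v]_{1/2,D}}{s^{1/2}}+\langle|\nabla v|^\beta\rangle_D^{1/\beta}\le C\Big(\frac{\langle|v|^2\rangle_{D^*}^{1/2}}s+\Theta\Big),
$$

*where $\Theta=\sup_{D^*}(|\operatorname{div}v|+|\operatorname{curl}v|)$.*

*Proof.* We choose $\eta$ first, and then $s_0\ll\eta$. If $s\ge s_0$, the two boundaries are uniformly separated in $D^*$, and the estimate is the standard local one. Assume $s<s_0$.

Let $y_0$ be the coordinates of $x_0$, and let $d=h+g(y_0')\asymp s^2$. On the part of the gap above $\{|y'-y_0'|<8\eta s\}$, which lies in $D^*$, set

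$$
\Psi(y)=\Big(y',\ d\,\frac{y_3-f(y')}{h+g(y')}\Big).
$$

This map sends the gap to a flat slab of thickness $d$. It satisfies $|\nabla\Psi-\mathrm{Id}|\le C\eta$ and $|\nabla^2\Psi|\le C/s$. The field $\tilde v=(\nabla\Psi\,v)\circ\Psi^{-1}$ is tangent to both faces, and

$$
|\operatorname{div}\tilde v|+|\operatorname{curl}\tilde v|\le C\big(\Theta+\eta|\nabla\tilde v|+|\tilde v|/s\big). \tag{8.1}
$$

Reflect $\tilde v_1,\tilde v_2$ evenly and $\tilde v_3$ oddly across the faces, repeatedly. We obtain a Lipschitz field on an infinite cylinder, $2d$-periodic in the vertical direction, which still satisfies (8.1).

Let $\mathcal C_j$ be the cylinder centered at $\Psi(y_0)$ whose radius and half-height are $j\eta s$. Since $d\ll\eta s$, mean values on $\mathcal C_j$ are comparable to those on the corresponding part of the slab.

For a cutoff $\chi$ and $\gamma\in\{2,6,\beta\}$, the Calderón–Zygmund inequality in $\mathbb R^3$ reads

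$$
\|\nabla(\chi\tilde v)\|_{L^\gamma}\le C_\gamma\big(\|\operatorname{div}(\chi\tilde v)\|_{L^\gamma}+\|\operatorname{curl}(\chi\tilde v)\|_{L^\gamma}\big).
$$

For small $\eta$, the gradient term in (8.1) is absorbed. Hence, for $j\in\{2,4,6\}$,

$$
\langle|\nabla\tilde v|^\gamma\rangle_{\mathcal C_j}^{1/\gamma}\le C\big(\Theta+s^{-1}\langle|\tilde v|^\gamma\rangle_{\mathcal C_{j+2}}^{1/\gamma}\big).
$$

Apply this successively with $(\gamma,j)=(2,6),(6,4),(\beta,2)$. Between the steps, use the embeddings $H^1\subset L^6$ and $W^{1,6}\subset C^{1/2}$ at scale $\eta s$. Since $\Psi(D)\subset\mathcal C_2$, the lemma follows. $\square$

**Lemma 8.2.** *Every $v\in C^{1,\alpha}(\overline{\mathcal F})$ tangent to $\partial\mathcal F$ satisfies*

$$
[\nabla v]_\alpha\le C\big([\operatorname{div}v]_\alpha+[\operatorname{curl}v]_\alpha+h^{-2}\|v\|_{W^{1,\infty}}\big).
$$

*Proof.* In a fixed smooth bounded domain, tangent fields satisfy the Schauder estimate

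$$
\|w\|_{C^{1,\alpha}}\le C\big(\|\operatorname{div}w\|_{C^\alpha}+\|\operatorname{curl}w\|_{C^\alpha}+\|w\|_\infty\big),
$$

see [9, Lemma 1].

Let $\psi$ be a smooth function of $\theta$, equal to $1$ for $\theta\le1/3$ and to $0$ for $\theta\ge2/3$. Its spatial derivatives of order $j\le2$ are $O(h^{-j})$. Apply the Schauder estimate to $\psi v$, extended by zero, in $\Omega$. Apply it also to $(1-\psi)v$, extended by zero, in $\mathcal B\setminus\mathcal S$, where $\mathcal B\supset\overline\Omega$ is a large ball attached to the body.

Up to a rigid motion, neither domain depends on the position. Adding the two estimates proves the lemma. $\square$
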